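\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Vb}{\overline{V}}
\newcommand{\unr}{\mathrm{u}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}

\title{Reductions of crystalline Galois representations of Weights $(0,\dots,0,h)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent\textsc{Abstract}.
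We give a formula for the semisimplified mod $p$ reduction of an $n$-dimensional crystalline representation of $\Gal(\overline{\Q}_p/\Q_p)$ of Hodge--Tate weights $(0,\dots,0,h)$ in terms of the characteristic polynomial of its Frobenius. Dimension, weight and slopes are unbounded, and the Newton polygon can have any shape. The formula holds outside an explicit exceptional set of slopes, of asymptotic proportion $O(n^3/p)$. Outside this set it yields an $n$-dimensional analogue of the Breuil--Buzzard--Emerton conjecture.
\end{abstract}

\setcounter{section}{-1}
\tableofcontents

\section{Introduction}

Fix a prime $p$. Can the mod $p$ reduction of a crystalline representation be read off from its weights and the characteristic polynomial of its Frobenius? In dimension $2$ these data are a weight $k$ and an eigenvalue $a_p$, and the work done so far falls into three groups:
\begin{itemize}
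\item Small slopes have been treated by the $p$-adic Langlands correspondence: $v(a_p)<1$ in \cite{BG09,BG13}, and $1\le v(a_p)<2$ in \cite{BGR,BG,GR}. With some weights excluded, slope $2$ is in \cite{GM}, the slopes in $(2,3)$ are in the article \cite{NP} of Nagel and Pande, and many non-integral slopes below $p-1$ are in \cite{A1,BGV}.
\item For slopes that are large compared with $k$ the reduction is that of $a_p=0$, by \cite{BLZ,BL,A2}.
\item For $p\ge 11$ the ghost theorem of \cite{LTXZ}, extended in \cite{W}, finds the slopes of all crystalline lifts of a sufficiently generic reducible representation.
\end{itemize}
In dimension $n\geq3$, the weights restrict the possible reductions by \cite{BGK}. We know of no earlier formula that selects the right one when the slopes range over an interval of the size of the weights.

The opening question makes sense in dimension $n$ when the Hodge filtration is a line or a hyperplane. Every other nontrivial flag variety has dimension greater than $n-1$, so the filtration then carries further moduli. Up to twist and duality we are thus led to the weights $(0,\dots,0,h)$. This article answers the question for these weights, for all $n$ and $h$ and for most slopes.

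\subsection{The representations and their parameters}

Let $\E$ be a finite extension of $\Q_p$, to be enlarged whenever necessary, with valuation normalized by $v(p)=1$. Put $\cG=\Gal(\overline{\Q}_p/\Q_p)$ and let $\cI$ be its inertia group. Let $n\ge2$ and $h\ge1$, and let $P\in\mathcal O_\E[X]$ be monic of degree $n$ with $v(P(0))=h$. Let Frobenius act on $\E[X]/(P)$ by $X$, and put
\[
\Fil^0=\E[X]/(P),\qquad \Fil^1=\dots=\Fil^h=\E\cdot1,\qquad \Fil^{h+1}=0 .
\]
No proper submodule contains $1$, so this module is admissible. It is $D_{\rm cris}(V_{h,P}^*)$ for a crystalline representation $V_{h,P}$ of weights $(0,\dots,0,h)$. Every irreducible crystalline representation of these weights arises in this way. For $h=k-1$ and $P=X^2-a_pX+p^{k-1}$ we obtain $V_{k,a_p}$. We write $\Vb_{h,P}$ for the semisimplified reduction.

Let $\omega_f$ be the fundamental character of level $f$, and $\omega=\omega_1$. Let $\unr(\beta)$ be the unramified character with value $\beta$ on arithmetic Frobenius. For $x\in\Z_{(p)}$ put
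\[
\omega^{[x]}:=\omega_f^{(p^f-1)x},\qquad\text{where $f$ is such that }(p^f-1)x\in\Z .
\]
This identifies $\Z_{(p)}/\Z$ with the group of mod $p$ characters of $\cI$.

\subsection{Main Theorems}

Write $P=P_1\cdots P_d$ with monic and pairwise coprime factors
\[
P_i=X^{n_i}-A_{i,1}X^{n_i-1}-\dots-A_{i,n_i},\qquad \alpha_i:=A_{i,n_i},\qquad q_i:=p^{n_i}.
\]
On a first reading one may take all $n_i=1$, so that the $\alpha_i$ are the roots of $P$.

For $a\in\Z^d$ put $\lambda_i:=a_i/(q_i-1)$. We call $a$ \emph{generic} if:
\begin{enumerate}[(G1)]
\item $a_1\ge0$, and $q_i\lambda_i+1\le\lambda_{i+1}$ for $i<d$;
\item the $n$ numbers $p^t\lambda_i$, for $0\le t<n_i$, are at mutual distance at least $11/p$ in $\R/\Z$;
\item for $i\ne j$ and every integer $k\ne0$,
\[
6n\,v(k)\le p\,|k-(\lambda_i-\lambda_j)|\quad\text{and}\quad 6n\,v(k)\le|k-(q_i\lambda_i-q_j\lambda_j)|;
\]
\item for $i\neq j$, the integer $\lceil q_i\lambda_i-\lambda_j\rceil$ is prime to $p$.
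\end{enumerate}
For $i<j$ put $b_{ij}:=\lfloor\lambda_j-\lambda_i\rfloor$ and
\[
\gamma_{ij}:=\binom{b_{ij}}{a_i}\Big/\binom{b_{ij}+a_j}{a_i},\qquad
\gamma_i:=\prod_{j>i}\gamma_{ij}\prod_{j<i}\gamma_{ji}^{-1},\qquad
y_i:=v(\alpha_i)-a_i-v(\gamma_i).
\]
We call a permutation $\tau$ of $\{1,\dots,d\}$ \emph{compatible} if there are distinct points $\xi_1,\dots,\xi_d$ of $\Q/\Z$, in the same cyclic order as $\lambda_1,\dots,\lambda_d$, such that $\xi_{\tau i}=\xi_i+y_i$ for all $i$.

\begin{theorem}\label{thm:main}
Let $a$ be generic. Assume that $0\le y_i<1$ for all $i$, and that
\begin{equation}\label{eq:inner}
v(A_{i,t})\ge(p^t-1)\lambda_i+n\log_p(ph)+5\qquad\text{for }0<t<n_i .
\end{equation}
Let $\tau$ be compatible, and let $\nu\in\Z_{(p)}^d$ be the solution of
\begin{equation}\label{eq:nu}
q_i\nu_i-\nu_{\tau i}=a_i+\lceil\lambda_i-\lambda_{\tau i}\rceil\qquad(1\le i\le d).
\end{equation}
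Then
\[
\Vb_{h,P}|_{\cI}\;\cong\;\bigoplus_{i=1}^d\bigoplus_{t=0}^{n_i-1}\omega^{[p^t\nu_i]},
\]
and the irreducible summands of $\Vb_{h,P}$ correspond to the cycles of $\tau$. Moreover:
\begin{enumerate}[(i)]
\item If $\sum_{i\in S}v(\alpha_i)\notin\Z$ for every nonempty proper subset $S$ of $\{1,\dots,d\}$, then some $d$-cycle is compatible. Hence $\Vb_{h,P}$ is irreducible.
\item If $n_i=1$ and $y_i=0$ for all $i$, then
\[
\Vb_{h,P}\cong\bigoplus_{i=1}^n\omega^{a_i}\,\unr\Bigl(\,\overline{\alpha_i\,p^{-a_i}\gamma_i^{-1}}\,\Bigr).
\]
\item If $d\le3$, then a compatible permutation always exists.
\end{enumerate}
\end{theorem}

The unramified twists for general $\tau$ are given in \eqref{eq:det}. For a single factor, neither genericity nor the logarithmic margin is needed:

\begin{theorem}\label{thm:large}
Let $p$ be any prime and $P=X^n-A_1X^{n-1}-\dots-A_n$. If
\[
v(A_t)>h\,\frac{p^t-1}{p^n-1}\qquad\text{for }0<t<n,
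\]
then $\Vb_{h,P}\cong\Vb_{h,X^n-A_n}$, and its restriction to $\cI$ is $\bigoplus_{t=0}^{n-1}\omega_n^{hp^t}$.
\end{theorem}

Every $P$ has a natural factorization of the required kind. Let $\sigma_t$ be the sum of the $t$ smallest slopes of $P$, and form the lower convex hull of the points $(p^t,\sigma_t)$, for $0\le t\le n$. Its vertices are also breaks of the usual Newton polygon, so they cut $P$ into coprime factors. Convexity then says, for $\lambda_i'=v(\alpha_i)/(q_i-1)$, that
\[
q_i\lambda'_i<\lambda'_{i+1}\qquad\text{and}\qquad v(A_{i,t})\ge(p^t-1)\lambda_i' .
\]
These are (G1) and \eqref{eq:inner} up to errors $O(\log h)$. By Proposition~\ref{prop:count}, for each shape $(n_1,\dots,n_d)$ with $d\ge2$, all but a proportion $O(n^3/p)$ of the possible vectors $(\lfloor v(\alpha_i)\rfloor)_i$ come from a generic $a$, as $h\to\infty$.

Let us compare with the known results for $n=2$.
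\begin{itemize}
\item For generic $a=(s,h-1-s)$ and $b=\lfloor\frac{h-1-2s}{p-1}\rfloor$, Theorem~\ref{thm:main} gives $\ind(\omega_2^{h+(p-1)(s-b)})$ when $s<v(a_p)-v(\gamma_1)<s+1$.
\item Take $s=2$ and $k-2\equiv e \bmod (p-1)$, with $6\le e\le p$. The exponent is $e+2p-1$, and $\gamma_1$ is a unit exactly when $k-2\not\equiv e,e-1\bmod p$. This agrees with the main case of \cite{NP}.
\item For $a=(1,h-1)$, part (ii) gives the parameter $\frac{a_p}{p}\cdot\frac{e}{e-(k-2)}$ of \cite{BGR}.
\item Part (i) is the analogue of the Breuil--Buzzard--Emerton conjecture \cite[Conjecture~4.1.1]{BG16}, whose very generic case is proved in \cite{LTXZ}.
\item The bound in Theorem~\ref{thm:large} is the bound $(k-1)/(p+1)$ observed by Gouv\^ea \cite{G}.
\end{itemize}
The main novelty lies in the dimensions $n\ge3$.

Our answer is not complete. We leave open:
\begin{itemize}
\item the non-generic vectors $a$; note that (G2) forces $p\ge11n$;
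\item the Newton polygons within $O(\log h)$ of a change of shape, unless Theorem~\ref{thm:large} applies;
\item for $d\ge4$, those slopes with an integral partial sum for which no permutation is compatible.
\end{itemize}

\subsection{Outline}

We work with Kisin's $\varphi$-module on the open unit disc and make no use of the Langlands correspondence. Section~\ref{sec:ground} recalls this module and estimates some products of consecutive integers.

Section~\ref{sec:basis} writes down a basis of the module near the point $u=-p$. Its coordinates are hypergeometric polynomials, obtained by cutting a divided difference into $d$ pieces. In this basis, Frobenius is a monomial matrix up to three error terms. The numbers $\gamma_i$ arise as ratios of lowest to highest coefficients.

Section~\ref{sec:elim} removes the error terms. Section~\ref{sec:sep} finds the permutation $\tau$, and Section~\ref{sec:count} counts the generic vectors.

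The plan of normalizing Kisin's module on a small region and then descending is due to Bergdall and Levin \cite{BL}. Our Lemma~\ref{lem:gauge} is a variant of their row reduction and of the gauge bases of \cite{LLLM}. The polynomials are classical Hermite--Pad\'e approximants, as in \cite{M}. Yamashita and Yasuda have announced a computation of two-dimensional reductions by hypergeometric Wach modules.

\section{Groundwork}\label{sec:ground}

\subsection{The filtered module}

The module $D=D_{\rm cris}(V_{h,P})$ is dual to $\E[X]/(P)$. It is given by a Frobenius $\Phi$, whose inverse has characteristic polynomial $P$, and by a linear form $\ell$ that is cyclic for $\Phi$. The filtration has jumps $-h$ and $0$, with $\Fil^0D=\ker\ell$.

We use the following model. Let $D$ have the basis $e_{i,t}$, indexed by $J=\{(i,t):0\le t<n_i\}$, and put $e_{i,n_i}:=\alpha_i^{-1}e_{i,0}$. Define
\[
\Phi_0e_{i,t}=e_{i,t+1},\qquad Be_{i,0}=\sum_{0<t<n_i}A_{i,t}e_{i,t},\qquad \ell(e_{i,0})=1,
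\]
and let $B$ and $\ell$ vanish on $e_{i,t}$ for $0<t<n_i$. Put
\[
\Phi:=\Phi_0(1-B).
\]
Then $\Phi^{-1}e_{i,t}=e_{i,t-1}$ for $2\le t\le n_i$, and $\Phi^{-1}e_{i,1}=\sum_{t=1}^{n_i}A_{i,t}e_{i,t}$. So $\Phi^{-1}$ has characteristic polynomial $P_i$ on the $i$-th block. The matrix $(\ell(\Phi^{-s}e_{i,t}))_{1\le s,t\le n_i}$ is unitriangular, so $\ell$ is cyclic on each block. As the $P_i$ are coprime, $\ell$ is cyclic on $D$. Put
\[
\Lambda:=\{f\in\E[u,u^{-1}]\otimes D:\ (u+p)^h\text{ divides }\ell(f)\}.
\]

\subsection{Kisin's module}

Let $\varphi$ act $\E$-linearly on series in $u$ by $u\mapsto u^p$. Let $\cG_\infty\subset\cG$ be the subgroup that fixes a compatible system of $p$-power roots of $-p$.

\begin{theorem}[Kisin, Kedlaya]\label{thm:KK}
There is a vector bundle $\cM\subset\mathcal O\otimes D$ on the open unit disc with the following properties.
\begin{enumerate}[(i)]
\item On $1/p<v(u)<\infty$ it is generated by $\Lambda$.
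\item Away from $u=-p$, the map $\varphi\otimes\Phi$ identifies $\varphi^*\cM$ with $\cM$.
\item Suppose that $\cM$ has a basis over some annulus $0<v(u)\le r$ in which the matrix $Q$ of Frobenius and its inverse have all their Laurent coefficients in $\mathcal O_\E$. Then $Q$ defines the \'etale $\varphi$-module of a $\cG_\infty$-stable lattice in $V_{h,P}$.
\end{enumerate}
\end{theorem}

Here $\cM$ is the module $\cM(D)$ of \cite[\S1.2]{Ki}, after a Tate twist that makes $D$ effective and is then undone. By \cite[\S1.3 and Proposition~2.1.5]{Ki}, it has an \'etale descent to the bounded Robba ring which corresponds to $V_{h,P}|_{\cG_\infty}$. By \cite[Theorem~6.3.3]{Ke} such a descent is unique, and this gives (iii).

We use covariant functors, so that $\varphi(b)=\beta^{-1}u^{-m}b$ corresponds mod $p$ to $\omega^m\unr(\beta)$. Semisimple mod $p$ representations of $\cG$ are tame, and $\cG_\infty$ surjects onto the tame quotient of $\cG$. Hence the reduction of $Q$ determines $\Vb_{h,P}$.

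\subsection{Products of consecutive integers}

For a half-open real interval $S$ that avoids $0$, let $\Pi S$ be the product of the integers in $S$. Let $v_{\max}(S)$ be the largest of their valuations, or $0$ if there are none.

\begin{lemma}\label{lem:consec}
If $S$ has length $x$, then
\[
v(\lfloor x\rfloor!)\le v(\Pi S)\le v_{\max}(S)+v(\lfloor x\rfloor!)\le v_{\max}(S)+\frac{x}{p-1}.
\]
\end{lemma}
\begin{proof}
The interval contains $\lfloor x\rfloor$ or $\lfloor x\rfloor+1$ consecutive integers, which gives the first inequality. If $k_0$ is one of largest valuation, then $v(k)\le v(k-k_0)$ for all the others, and the product of these differences divides $\lfloor x\rfloor!$.
\end{proof}

Call a pair $(\nu,\tau)$ \emph{admissible} if
\begin{itemize}
\item $\nu_1\ge0$, $q_i\nu_i<\nu_{i+1}$ for $i<d$, and the $\nu_i$ are distinct modulo $\Z$;
\item the numbers $m_i:=q_i\nu_i-\nu_{\tau i}$ are integers with sum $h$.
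\end{itemize}
Then the intervals $I_i:=[\nu_i,q_i\nu_i]$ are disjoint and have total length $h$. Their union $I$ lies in $[0,ph]$. For $s\in I$ put
\[
c(s):=\prod_{k\in\Z\setminus\{0\},\ s+k\in I}k^{-1}.
\]

\begin{lemma}\label{lem:nu}
Under the hypotheses of Theorem~\ref{thm:main}, the pair $(\nu,\tau)$ is admissible, and $0\le q_i(\nu_i-\lambda_i)<1$. The points $\xi_i$ can be lifted to $\Q$ so that $\lfloor\xi_i-\xi_j\rfloor=\lfloor\nu_i-\nu_j\rfloor$ and
\begin{equation}\label{eq:m}
m_i=a_i+y_i+\xi_i-\xi_{\tau i}.
\end{equation}
\end{lemma}
\begin{proof}
Put $\epsilon_i=\nu_i-\lambda_i$. By \eqref{eq:nu} and (G2), we have $q_i\epsilon_i=\epsilon_{\tau i}+\theta_i$ with $0\le\theta_i\le1-11/p$. Iterating this shows $\epsilon_i\ge0$. The maximum $\epsilon$ of the $q_i\epsilon_i$ satisfies $\epsilon\le\epsilon/p+1-11/p$, so $\epsilon<1$.

Now (G1) gives $q_i\nu_i<\nu_{i+1}$. Since $0\le\epsilon_i<1/p$, (G2) shows that for $i\ne j$ the numbers $\nu_i-\nu_j$ and $\lambda_i-\lambda_j$ lie strictly between the same two consecutive integers. As the cyclic orders agree, we can lift the $\xi_i$ so that $\xi_i-\xi_j$ lies there too.

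The number $y_i+\xi_i-\xi_{\tau i}$ is an integer and $0\le y_i<1$. So it equals $\lceil\xi_i-\xi_{\tau i}\rceil=\lceil\lambda_i-\lambda_{\tau i}\rceil$, which is \eqref{eq:m}. Finally $\prod\gamma_i=1$, whence $\sum m_i=\sum v(\alpha_i)=h$.
\end{proof}

\begin{lemma}\label{lem:c}
Under the hypotheses of Theorem~\ref{thm:main}, let $0<x\le(q_i-1)\nu_i$.
\begin{enumerate}[(i)]
\item $v\bigl(c(\nu_i+x)/c(\nu_i)\bigr)$ is at least $-px/5-x/10$, and at least $-n\log_p(ph)$.
\item $v\bigl(c(q_i\nu_i-x)/c(q_i\nu_i)\bigr)\ge-3x/10$.
\item $c(\nu_i)/c(q_i\nu_i)$ has valuation $v(\gamma_i)$. If $\tau$ is the identity, it equals $(-1)^{a_i}\gamma_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Comparing the integers in the translates of $I_j$ gives
\begin{align*}
\frac{c(\nu_i+x)}{c(\nu_i)}&=\prod_j\frac{\Pi\,(q_j\nu_j-\nu_i-x,\ q_j\nu_j-\nu_i]}{\Pi\,[\nu_j-\nu_i-x,\ \nu_j-\nu_i)},\\
\frac{c(q_i\nu_i-x)}{c(q_i\nu_i)}&=\prod_j\frac{\Pi\,[\nu_j-q_i\nu_i,\ \nu_j-q_i\nu_i+x)}{\Pi\,(q_j\nu_j-q_i\nu_i,\ q_j\nu_j-q_i\nu_i+x]}.
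\end{align*}
All these intervals avoid $0$, because the $I_j$ are disjoint, and they lie in $[-ph,ph]$. So the second bound in (i) follows from Lemma~\ref{lem:consec}.

For $j\ne i$ and $k\neq0$, (G3) and Lemma~\ref{lem:nu} give
\[
5n\,v(k)\le p\,|k-(\nu_j-\nu_i)|\quad\text{and}\quad 5n\,v(k)\le|k-(q_j\nu_j-q_i\nu_i)|.
\]
By Lemma~\ref{lem:consec}, the $j$-th denominator therefore has valuation at most $\frac{px}{5n}+\frac x{p-1}$ in the first product, and at most $\frac{x}{5n}+\frac x{p-1}$ in the second. For $j=i$ the denominator is $\pm\lfloor x\rfloor!$ and obeys the same bounds. Since $p\ge11n$, summing over $j$ gives the first bound in (i), and (ii).

For (iii), the interval $I_i$ contributes only a sign to the ratio. For $j\ne i$, we claim that the multiples of $p$ in $I_j-\nu_i$ and in $I_j-q_i\nu_i$ do not change when $\nu$ is replaced by $\lambda$. Up to sign and exchange of $i$ and $j$, there are three kinds of endpoints:
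\begin{itemize}
\item $\lambda_j-\lambda_i$ moves by less than $1/p$, and meets no integer by (G2);
\item $q_j\lambda_j-q_i\lambda_i$ moves by less than $1$, and meets no multiple of $p$ by (G1) and (G3);
\item $q_i\lambda_i-\lambda_j$ moves by an amount in $(-1/p,1)$. By (G2) the only integer it can meet is $\lceil q_i\lambda_i-\lambda_j\rceil$, which is prime to $p$ by (G4).
\end{itemize}
So we may compute with $\lambda$ in place of $\nu$. If $\tau$ is the identity, then $\nu=\lambda$ anyway. For $j>i$ and $b=b_{ij}$, the $j$-th interval contributes
\[
\frac{(b-a_i+1)\cdots(b-a_i+a_j)}{(b+1)\cdots(b+a_j)}=\gamma_{ij}.
\]
For $j<i$ and $b=b_{ji}$, it contributes
\[
\frac{(b+a_i-a_j+1)\cdots(b+a_i)}{(b-a_j+1)\cdots b}=\gamma_{ji}^{-1}.
\]
The $i$-th interval contributes $(-1)^{a_i}$.
\end{proof}

\section{A hypergeometric basis of $\Lambda$}\label{sec:basis}

In this section $(\nu,\tau)$ is any admissible pair and $\xi$ is any vector in $\Q^d$. We fix powers $p^{\xi_i}$ in $\E$ and put $z:=-u/p$.

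Matrices are indexed by $J$. We write $E_{\iota\kappa}$ for the matrix units and abbreviate the index $(i,0)$ to $i$. Put $\nu_{(i,t)}:=p^t\nu_i$, and define the \emph{degree} of a monomial by
\[
\deg(u^kE_{\iota\kappa}):=k+\nu_\kappa-\nu_\iota .
\]
The degree is additive on nonzero products.

Let $Y$ be the matrix with columns
\[
Y_{j,0}=p^{-\xi_j}\sum_{i=1}^d\ \sum_{s\in I_i\cap(\nu_j+\Z)}c(s)\,z^{s-\nu_j}\,e_{i,0},
\qquad
Y_{j,t}=p^{-\xi_j}c(\nu_j)\,e_{j,t}\quad(t>0).
\]
We record its leading terms at $0$ and at $\infty$ in two matrices:
\begin{itemize}
\item $C_0$ is the scalar $p^{-\xi_i}c(\nu_i)$ on the $i$-th block;
\item $C_\infty$ has $p^{-\xi_{\tau i}}c(q_i\nu_i)z^{m_i}e_{i,0}$ as its column $(\tau i,0)$, and the same columns as $Y$ for $t>0$.
\end{itemize}
Write $Y=C_0U=C_\infty L$. Because the $\nu_i$ are distinct modulo $\Z$, the matrix $U-1$ is a sum of monomials
\begin{equation}\label{eq:U}
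\frac{c(\nu_i+x)}{c(\nu_i)}\,p^{\xi_i-\xi_j}z^kE_{ij}\qquad\text{of degree }x>0,
\end{equation}
and $L-1$ is a sum of monomials
\begin{equation}\label{eq:L}
\frac{c(q_i\nu_i-x)}{c(q_i\nu_i)}\,p^{\xi_{\tau i}-\xi_j}z^kE_{\tau i,j}\qquad\text{of degree }-x<0 .
\end{equation}

\begin{proposition}\label{prop:basis}
The columns of $Y$ form a basis of $\Lambda$.
\end{proposition}
\begin{proof}
The half-open intervals $[\nu_i,q_i\nu_i)$ together contain
\[
\sum_i\bigl(m_i+\lceil\nu_{\tau i}-\nu_j\rceil-\lceil\nu_i-\nu_j\rceil\bigr)=h
\]
elements of $\nu_j+\Z$. Exactly one right endpoint lies in $\nu_j+\Z$. So $I\cap(\nu_j+\Z)$ has $h+1$ elements. Up to a common sign, the numbers $c(s)$ are the coefficients of the divided difference at these nodes. Hence $\sum_s c(s)(s-\nu_j)^e=0$ for $0\le e<h$. This says that $\ell(Y_{j,0})$ vanishes to order $h$ at $z=1$. So all columns of $Y$ lie in $\Lambda$.

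In each term of the expansion of a determinant, the exponent of $u$ is the sum of the degrees. Thus $\det U\in1+u\E[u]$ and $\det L\in1+u^{-1}\E[u^{-1}]$. As $\det C_\infty$ is a constant times $u^h$, we see that $\det Y$ is a polynomial of degree $h$. The determinant of any $n$ elements of $\Lambda$ is divisible by $(u+p)^h$, and they form a basis when the quotient is a unit. The claim follows.
\end{proof}

Put $M:=C_\infty^{-1}\Phi_0C_0$. This is a monomial matrix. On the standard basis $(b_\iota)$ it acts by $b_{i,t}\mapsto b_{i,t+1}$ for $t<n_i-1$, and by
\begin{equation}\label{eq:mu}
b_{i,n_i-1}\mapsto\mu_iu^{-m_i}b_{\tau i,0},\qquad
\mu_i=\frac{(-p)^{m_i}\,p^{\xi_{\tau i}-\xi_i}\,c(\nu_i)}{\alpha_i\,c(q_i\nu_i)} .
\end{equation}
Put $F(Z):=M\varphi(Z)M^{-1}$. The ring homomorphism $F$ sends monomials to monomials and multiplies their degrees by $p$. If the $\mu_i$ are units, it preserves the valuations of their coefficients. Since $C_0$ commutes with $B$, the matrix of Frobenius in our basis is
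\begin{equation}\label{eq:Q}
Y^{-1}\Phi\,\varphi(Y)=L^{-1}\,F(1-B)\,F(U)\,M .
\end{equation}

\section{Eliminating the terms of positive degree}\label{sec:elim}

\subsection{A contraction argument}

Assume that the $\mu_i$ are units. For $\zeta\in\R^J$ define a second degree by $\deg'(u^kE_{\iota\kappa}):=k+\zeta_\kappa-\zeta_\iota$. We assume one of the following:
\begin{enumerate}[(H1)]
\item $\zeta_\iota=\nu_\iota$ for all $\iota\in J$; or
\item on every monomial, $\deg$ and $\deg'$ have the same floor and the same ceiling, and every positive value of $\deg$ is at least $1/p$.
\end{enumerate}
In both cases $\deg$ and $\deg'$ have the same sign, and there is $\eta>0$ such that
\begin{equation}\label{eq:gain}
\deg'F(Z)\ge\deg'Z+\eta\qquad\text{for every monomial $Z$ of positive degree.}
\end{equation}
Under (H1) this holds because the degrees form a discrete set. Under (H2), let $x=\deg Z$. Then $\deg'F(Z)\ge\lfloor px\rfloor\ge\lfloor x\rfloor+1>\deg'Z$, and $\deg'$ takes only finitely many values modulo $\Z$.

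For rational $r$ with $1/p<r<1$, let $\cA$ be the algebra of matrices of analytic functions on the circle $v(u)=r$. Put
\[
w_r(c\,u^kE_{\iota\kappa}):=v(c)+r\deg'(u^kE_{\iota\kappa}),
\]
and let $w_r$ of a series be the minimum over its terms. Then $w_r(ZZ')\ge w_r(Z)+w_r(Z')$, and $\cA$ is complete for $w_r$. Decompose $\cA=\cA_{>0}\oplus\cA_{\le0}$ according to degree. Both summands are closed under products. Elements of $\cA_{>0}$ converge on $r\le v(u)<\infty$, and elements of $\cA_{\le0}$ converge on $0\le v(u)\le r$.

\begin{lemma}\label{lem:gauge}
Let $Z\in\cA$ with $w_r(Z)>0$. There are $G\in\cA_{>0}$ and $Z'\in\cA_{\le0}$, both with positive $w_r$, such that $g=1+G$ satisfies
\[
g^{-1}(1+Z)M\,\varphi(g)=(1+Z')M .
\]
\end{lemma}
\begin{proof}
The equation reads $(1+Z)F(g)=g(1+Z')$, that is,
\[
G-F(G)+Z'=Z+Z\,F(G)-G\,Z' .
\]
By \eqref{eq:gain}, $F$ is a strict contraction of $\cA_{>0}$. So the left side is a bijective linear isometry from $\cA_{>0}\oplus\cA_{\le0}$ onto $\cA$. The right side maps the ball $w_r\ge w_r(Z)$ into itself, and it raises $w_r$ of differences by at least $w_r(Z)$. The contraction principle applies.
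\end{proof}

\begin{corollary}\label{cor:crit}
Let the columns of $T$ be a basis of $\cM$ on $r\le v(u)\le pr$. Suppose that $T^{-1}\Phi\,\varphi(T)=(1+Z)M$ on the circle $v(u)=r$, with $w_r(Z)>0$. Then $\Vb_{h,P}$ is given by the reduction of $M$. In particular
\[
\Vb_{h,P}|_{\cI}\cong\bigoplus_{\iota\in J}\omega^{[\nu_\iota]}.
\]
\end{corollary}
\begin{proof}
Take $g$ and $Z'$ from Lemma~\ref{lem:gauge}. Since $g^{\pm1}\in1+\cA_{>0}$, the matrix $T'=Tg$ is again a basis on the annulus. On the circle its Frobenius matrix is $Q=(1+Z')M$, and $Q$ is invertible on $0\le v(u)\le r$.

By Theorem~\ref{thm:KK}(ii), $\Phi\varphi(T')Q^{-1}$ is a basis of $\cM$ on $r/p\le v(u)\le r$. It agrees with $T'$ on the circle, so it extends $T'$. Repeating this extends $T'$ to a basis on $0<v(u)\le pr$ whose Frobenius matrix is $Q$.

All terms of $Z'$ and of $(1+Z')^{-1}-1$ have $\deg'\le0$ and $w_r>0$. So their coefficients have positive valuation. Hence Theorem~\ref{thm:KK}(iii) applies, and $Q$ has the same reduction as $M$.

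Finally, $M\varphi$ permutes the vectors $u^{\nu_\iota}b_\iota$ up to constants, and inertia acts on $u^{\nu_\iota}$ by $\omega^{[\nu_\iota]}$. This gives the restriction to $\cI$.
\end{proof}

\subsection{A single factor}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Take $d=1$ and $\nu_1=h/(p^n-1)$, and use (H1). We have $c(\nu_1+x)=(-1)^x/(x!\,(h-x)!)$ for $x=0,\dots,h$. So $\mu_1=p^h/A_n$ is a unit. The matrices $U$ and $L$ are diagonal, and their only entries different from $1$ are $(1+u/p)^h$ and $(1+p/u)^h$. Hence
\[
w_r(L-1)\ge1-r>0,\qquad w_r(F(U)-1)\ge pr-1>0 .
\]
The term of $B$ with coefficient $A_t$ has degree $-(p^t-1)\nu_1$. Therefore
\[
w_r(F(B))=\min_{0<t<n}\bigl(v(A_t)-pr\,(p^t-1)\nu_1\bigr),
\]
which is positive for $r$ close enough to $1/p$. By \eqref{eq:Q}, Corollary~\ref{cor:crit} applies to $T=Y$. The matrix $M$ does not depend on $A_1,\dots,A_{n-1}$.
\end{proof}

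\subsection{Several factors}

For several factors, $F(B)$ is small only on circles with $r$ near $1/p$, where $F(U)$ need not be close to $1$. We therefore use two circles in succession.

\begin{proposition}\label{prop:red}
Under the hypotheses of Theorem~\ref{thm:main}, and with $\xi$ as in Lemma~\ref{lem:nu}, the $\mu_i$ are units and $\Vb_{h,P}$ is given by the reduction of $M$.
\end{proposition}
\begin{proof}
By \eqref{eq:m}, \eqref{eq:mu} and Lemma~\ref{lem:c}(iii),
\[
v(\mu_i)=a_i+y_i+v(\gamma_i)-v(\alpha_i)=0 .
\]
By Lemma~\ref{lem:nu} there is an increasing bijection $H$ of $\R$ with $H(s+1)=H(s)+1$ and $H(\nu_i)=\xi_i$. Put $\zeta_\iota=H(\nu_\iota)$. We have $0\le p^t(\nu_i-\lambda_i)<1/p$ for $t<n_i$. So by (G2) every positive degree is at least $10/p$, and (H2) holds.

\emph{Step 1: the terms $L$ and $U$, on the circle $r=1/2$.}
Let a monomial \eqref{eq:L} have $\deg'=-x'$, so that $x'>\max(0,x-1)$. As $v(z^k/u^k)=-k$, its value under $w_{1/2}$ is
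\[
v\bigl(c(q_i\nu_i-x)/c(q_i\nu_i)\bigr)+x'-x'/2 .
\]
By Lemma~\ref{lem:c}(ii), the first summand is an integer that is at least $-3x/10$. If $x\le3$, it is therefore nonnegative. If $x>3$, then $x'/2>(x-1)/2>3x/10$. Hence $w_{1/2}(L-1)>0$.

Let $Z$ be a monomial \eqref{eq:U}. Then $\deg'Z<x+1$ and $\deg'F(Z)>px-1>0$, so
\begin{equation}\label{eq:FU}
w_r(F(Z))>v\bigl(c(\nu_i+x)/c(\nu_i)\bigr)-(x+1)+r(px-1).
\end{equation}
Take $r=1/2$ and use Lemma~\ref{lem:c}(i), together with $p\ge22$ and $px\ge10$. The right side is then at least
\[
\tfrac3{10}px-\tfrac{11}{10}x-\tfrac32\ \ge\ \tfrac14px-\tfrac32\ \ge\ 1 .
\]
Thus Lemma~\ref{lem:gauge} applies to $Q_0:=Y^{-1}\Phi_0\varphi(Y)=L^{-1}F(U)M$. It provides $g$ and $Z'$ with
\begin{equation}\label{eq:step1}
g=Q_0\,\varphi(g)\,M^{-1}(1+Z')^{-1}\qquad\text{on }v(u)=1/2 .
\end{equation}

\emph{Step 2: the term $B$, on a circle with $r$ close to $1/p$.}
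The right side of \eqref{eq:step1} is analytic and invertible on $1/p<v(u)\le1/2$. So it continues $g$ to an invertible matrix on $1/p<v(u)<\infty$, and $T=Yg$ is a basis of $\cM$ there. We have $U^{-1}B=B$, because $U$ fixes the $b_{i,t}$ with $t>0$. For $1/p<r<1/2$ we obtain
\[
T^{-1}\Phi\,\varphi(T)=(1+Z')(1-W)M,\qquad W:=F(g^{-1})\,F(B)\,F(U)\,F(g).
\]
As $Z'\in\cA_{\le0}$, we have $w_r(Z')\ge w_{1/2}(Z')>0$. We estimate the factors of $W$.
\begin{itemize}
\item A term of $g^{\pm1}$ of degree $x>0$ has a coefficient of valuation greater than $-(x+1)/2$. Its image under $F$ has $w_r>-(x+1)/2+(px-1)/p$. Hence $w_r(F(g^{\pm1}))\ge-1$.
\item By \eqref{eq:FU} and Lemma~\ref{lem:c}(i), we have $w_r(F(U))\ge-n\log_p(ph)-2$.
\item The term of $F(B)$ that comes from $A_{i,t}$ has $w_r\ge v(A_{i,t})-pr(p^t-1)\nu_i-r$. For $r$ close enough to $1/p$, this exceeds $v(A_{i,t})-(p^t-1)\lambda_i-1$. By \eqref{eq:inner} we get $w_r(F(B))>n\log_p(ph)+4$.
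\end{itemize}
Together these give $w_r(W)>0$, and Corollary~\ref{cor:crit} applies.
\end{proof}

\section{Reducibility and the permutation $\tau$}\label{sec:sep}

\begin{lemma}\label{lem:cycle}
Let $y_1,\dots,y_d$ be rational numbers with integral sum, and assume that no nonempty proper subfamily has integral sum. For every cyclic order on $\{1,\dots,d\}$ there are a $d$-cycle $\tau$ and distinct points $\xi_i\in\Q/\Z$ in that cyclic order such that $\xi_{\tau i}=\xi_i+y_i$.
\end{lemma}
\begin{proof}
Renumber so that the order is the standard one, and consider the simplex
\[
\Sigma=\Bigl\{\xi\in\R^d:\ \xi_1\le\dots\le\xi_d\le\xi_1+1,\ \ \sum\xi_i=0\Bigr\}.
\]
For $\xi\in\Sigma$, list the numbers $\xi_i+y_i+k$, for $k\in\Z$, with multiplicity as a nondecreasing sequence $(\xi'_j)_{j\in\Z}$. Then $\xi'_{j+d}=\xi'_j+1$. The sum $\xi_1'+\dots+\xi_d'$ is an integer, and it grows by $1$ when the numbering is shifted by $1$. Choose the numbering for which it is $0$.

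This defines a continuous map $\xi\mapsto(\xi'_1,\dots,\xi'_d)$ from $\Sigma$ to itself. By Brouwer's theorem it has a fixed point $\xi$. So there is a permutation $\tau$ with $\xi_i+y_i\equiv\xi_{\tau i}\bmod\Z$.

The $y_i$ along a cycle of $\tau$ have integral sum, so $\tau$ is a $d$-cycle. For $0<e<d$, the difference $\xi_{\tau^ei}-\xi_i$ is congruent to $y_i+y_{\tau i}+\dots+y_{\tau^{e-1}i}$, which is rational and not an integer. Hence the $\xi_i$ are distinct modulo $\Z$, and a common translation makes them rational.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:red} and Corollary~\ref{cor:crit} give the restriction to $\cI$. The characters $\omega^{[p^t\nu_i]}$ are distinct, as we saw when checking (H2). Frobenius permutes them by $p$-th powers, and by \eqref{eq:nu} the orbits correspond to the cycles of $\tau$. So each cycle $O$ gives an irreducible summand $\Vb_O$, of dimension $n_O=\sum_{i\in O}n_i$. This summand is determined by its restriction to $\cI$ and its determinant, and by \eqref{eq:mu},
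\begin{equation}\label{eq:det}
\det\Vb_O=\omega^{\sum_{i\in O}m_i}\ \unr\Bigl((-1)^{n_O-1}\prod_{i\in O}\bar\mu_i^{-1}\Bigr).
\end{equation}

Part (i) follows from Lemma~\ref{lem:cycle}, since $y_i\equiv v(\alpha_i)\bmod\Z$.

In (ii) the identity is compatible and $m_i=a_i$. By Lemma~\ref{lem:c}(iii) we have $\mu_i=p^{a_i}\gamma_i/\alpha_i$, and \eqref{eq:det} gives the claim.

For (iii), there are three cases. If all $y_i$ vanish, take the identity. If exactly two are nonzero, their sum is $1$. Place the two corresponding points at the prescribed distance, and the third point, if there is one, on the arc that gives the required cyclic order. This shows that the transposition is compatible. If three are nonzero, part (i) applies.
\end{proof}

\section{Counting the generic slopes}\label{sec:count}

In Theorem~\ref{thm:main} we have $\lfloor v(\alpha_i)\rfloor=a_i+v(\gamma_i)$. Denote this vector by $a^\sharp$. It has the same sum as $a$. Fix $p$ and $n_1,\dots,n_d$ with $d\ge2$. Let $\Delta_N$ be the set of all $a\in\Z^d$ of sum $N$ that satisfy (G1). A nonzero binomial coefficient $\binom bk$ has valuation at most $\log_pb$, so $a^\sharp-a=O(\log N)$ on $\Delta_N$.

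\begin{proposition}\label{prop:count}
There is an absolute constant $C$ such that, as $N\to\infty$, the generic $a\in\Delta_N$ give at least $(1-Cn^3/p-o(1))\,\#\Delta_N$ distinct vectors $a^\sharp$.
\end{proposition}
\begin{proof}
We may assume $p>24n$. Let $\delta$ run through the differences between an endpoint of $[\lambda_i,q_i\lambda_i]$ and an endpoint of $[\lambda_j,q_j\lambda_j]$, for $i\ne j$. Call $a\in\Delta_N$ \emph{good} if it satisfies (G2) and
\begin{equation}\label{eq:good}
100\,n\,v(k)\le|k-\delta|\qquad\text{for all $\delta$ and all integers }k\ne0 .
\end{equation}
Good vectors are generic.

Let $\phi$ be a fixed linear form in $a$. Suppose that, when one coordinate of $a$ is raised by $1$ and another is lowered by $1$, the form $\phi$ changes by a nonzero amount of size at most $\rho$. Counting along the lines in this direction shows that $\phi(a)$ lies within $\rho$ of $R\Z$ for a proportion at most $3\rho/R+O_{\phi,p,n}(\rho/N)$ of $\Delta_N$. We apply this twice:
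\begin{itemize}
\item to the $O(n^2)$ differences in (G2), whose steps are at most $2/(p-1)$, with $\rho=11/p$ and $R=1$;
\item to the $O(n^2)$ forms $\delta$, whose steps are at most $3$, with $\rho=100nt$ and $R=p^t$, for $1\le t=O(\log N)$.
\end{itemize}
So all but a proportion $O(n^3/p)+o(1)$ of $\Delta_N$ is good.

It remains to see that $a\mapsto a^\sharp$ is injective on good vectors. Let $a\neq a'$ be good, and put $e=\max|a_i-a_i'|$. The number $v(\gamma_i)$ is a signed sum of fewer than $4n$ terms $v(\lfloor|\delta|\rfloor!)$. Passing from $a$ to $a'$ moves each $\delta$ by at most $3e$. By \eqref{eq:good} and Lemma~\ref{lem:consec}, it changes $v(\gamma_i)$ by at most
\[
4n\Bigl(\frac{3e}{100n}+\frac{3e}{p-1}\Bigr)<e .
\]
Hence $a^\sharp\ne a'^\sharp$.
\end{proof}

\begin{thebibliography}{LTXZ}
\bibitem[A1]{A1} B.~Arsovski, \emph{On the reductions of certain two-dimensional crystalline representations}, arXiv:1711.03057.
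\bibitem[A2]{A2} B.~Arsovski, \emph{Limiting measures of supersingularities}, preprint.
\bibitem[BG]{BG} S.~Bhattacharya and E.~Ghate, \emph{Reductions of Galois representations for slopes in $(1,2)$}, Doc. Math. 20 (2015).
\bibitem[BG09]{BG09} K.~Buzzard and T.~Gee, \emph{Explicit reduction modulo $p$ of certain two-dimensional crystalline representations}, Int. Math. Res. Not. (2009).
\bibitem[BG13]{BG13} K.~Buzzard and T.~Gee, \emph{Explicit reduction modulo $p$ of certain 2-dimensional crystalline representations, II}, Bull. Lond. Math. Soc. 45 (2013).
\bibitem[BG16]{BG16} K.~Buzzard and T.~Gee, \emph{Slopes of modular forms}, in: Families of automorphic forms and the trace formula, Springer, 2016.
\bibitem[BGK]{BGK} B.~Bhatt, T.~Gee and M.~Kisin, \emph{Reduction modulo $p$ of crystalline Galois representations via $\mu_p$-equivariance}, arXiv:2607.08660.
\bibitem[BGR]{BGR} S.~Bhattacharya, E.~Ghate and S.~Rozensztajn, \emph{Reductions of Galois representations of slope $1$}, J. Algebra 508 (2018).
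\bibitem[BGV]{BGV} S.~Bhattacharya, E.~Ghate and R.~Vangala, \emph{Reductions of crystalline representations of fractional slope $<p-1$}, arXiv:2607.00930.
\bibitem[BL]{BL} J.~Bergdall and B.~Levin, \emph{Reductions of some two-dimensional crystalline representations via Kisin modules}, Int. Math. Res. Not. (2022).
\bibitem[BLZ]{BLZ} L.~Berger, H.~Li and H.~J.~Zhu, \emph{Construction of some families of 2-dimensional crystalline representations}, Math. Ann. 329 (2004).
\bibitem[G]{G} F.~Q.~Gouv\^ea, \emph{Where the slopes are}, arXiv:math/0009046.
\bibitem[GM]{GM} E.~Ghate and S.~Majumder, \emph{Reductions of Galois representations of slope $2$}, arXiv:2610.19293.
\bibitem[GR]{GR} E.~Ghate and V.~Rai, \emph{Reductions of Galois representations of slope $3/2$}, preprint, 2019.
\bibitem[Ke]{Ke} K.~S.~Kedlaya, \emph{Slope filtrations revisited}, Doc. Math. 10 (2005).
\bibitem[Ki]{Ki} M.~Kisin, \emph{Crystalline representations and $F$-crystals}, in: Algebraic geometry and number theory, Progr. Math. 253, 2006.
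\bibitem[LLLM]{LLLM} D.~Le, B.~V.~Le Hung, B.~Levin and S.~Morra, \emph{Potentially crystalline deformation rings and Serre weight conjectures: shapes and shadows}, Invent. Math. 212 (2018).
\bibitem[LTXZ]{LTXZ} R.~Liu, N.~X.~Truong, L.~Xiao and B.~Zhao, \emph{Slopes of modular forms and geometry of eigencurves}, arXiv:2302.07697.
\bibitem[M]{M} K.~Mahler, \emph{Ein Beweis des Thue--Siegelschen Satzes \"uber die Approximation algebraischer Zahlen f\"ur binomische Gleichungen}, Math. Ann. 105 (1931).
\bibitem[NP]{NP} E.~Nagel and A.~Pande, \emph{Reductions of modular Galois representations of Slope $(2,3)$}, arXiv:1801.08820.
\bibitem[W]{W} L.~Wang, \emph{The local and global ghost theorems in the non-generic case}, arXiv:2609.16714.
\end{thebibliography}

\end{document}
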